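# From pore-scale fluid–structure interaction to Biot's equations at finite strain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a periodic hyperelastic skeleton whose pores, of size $\varepsilon$, are filled with a Stokes fluid. The pore walls are free boundaries and no equation is linearised. We prove that this problem has a solution on every time interval on which the finite-strain Biot system has a smooth stable solution. It converges to the Biot solution at rate $O(\varepsilon)$, uniformly in space, and has an asymptotic expansion to all orders. The strains need not be small. For loads below a threshold independent of $\varepsilon$, we verify the hypotheses on every finite time interval.

## 1. Introduction

Biot's equations [4] describe a deformable porous solid saturated by a fluid. A basic problem is to derive them from elasticity and the Stokes equations at the pore scale. The best previous results are of three kinds.

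* **Linearised interaction.** Burridge and Keller [6] derived the linear Biot system formally. Convergence was proved by Nguetseng [15], by Clopeau, Ferrín, Gilbert and Mikelić [7], and by Meirmanov [13]. In these works the solid is linear and the fluid domain is frozen.
* **Formal nonlinear theories.** Brown, Popov and Efendiev [5], Collis, Brown, Hubbard and O'Dea [8], and Miller and Penta [14] treat the moving interface by formal expansions.
* **Evolving microstructure.** Wiedemann and Peter [19, 20] derive Darcy laws in pores whose motion is prescribed and of size $O(\varepsilon)$. They note in [20] that the nonlinear poroelastic limit is known only formally, and present their result as a step towards the fully coupled problem. For free boundaries in other models, Gahn, Peter, Pop and Wiedemann [10] treat reactive flow around spherical grains of varying radius. Eden [9] treats small shape changes of isolated osmotic membranes, without bulk flow or elasticity.

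We solve the fully coupled problem in the quasi-static regime with periodic boundary conditions. To my knowledge, this is the first rigorous derivation of poroelasticity in which the fluid domain moves with the solid. The existence time independent of $\varepsilon$ and the error estimates are also new. We do not treat inertia, outer boundaries, initial layers, or the evolution after buckling or pore closure.

The starting point is the idea of [19]: pull the Stokes equations back to a fixed periodic domain, and prove Korn and divergence estimates that are uniform under the transformation. Here the transformation is an unknown, and the elastic stress, which is $O(1)$, is opposed by a viscosity $\varepsilon^2$. Direct estimates therefore give only an existence time that vanishes with $\varepsilon$. Our main step is an energy inequality for the linearisation, including all shape derivatives, whose Gronwall constant is independent of $\varepsilon$ (Proposition 6). It rests on the Piola identity and a two-scale splitting of the pressure.

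We also use Strang's method [17] of combining a high-order approximation with linear stability, and Angenent's parameter trick [3] for regularity. Condition (S1) below is a pressurised version of the microscopic stability condition of Geymonat, Müller and Triantafyllidis [12].

## 2. Setting and results

Let a smooth embedded surface divide $\mathbb R^3$ into two connected, open, $\mathbb Z^3$-periodic sets $O_s$ (solid) and $O_f$ (fluid). Denote the two phases and the interface in $Y=\mathbb R^3/\mathbb Z^3$ by $Y_s,Y_f,\Gamma$. For $1/\varepsilon\in\mathbb N$, denote their $\varepsilon$-scaled versions in $\Omega=\mathbb R^3/\mathbb Z^3$ by $\Omega_s,\Omega_f,\Gamma_\varepsilon$. The normal $n$ points out of the solid. We write $g^\varepsilon(t,x)=g(t,x,x/\varepsilon)$. The divergence of a matrix acts on rows.

The stored energy $W$ is smooth on $\{\det F>0\}$. The loads are a smooth mean deformation gradient $A(t)$ and a smooth force $f(t,x)$ with $\int_\Omega f=0$. To balance the total force, put $f_\varepsilon=f-|\Omega_s|^{-1}\int_{\Omega_s}f$. By Fourier series, $f-f_\varepsilon$ and its derivatives are $O(\varepsilon^k)$ for every $k$.

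### The pore-scale problem

Let $\psi(t)$ be a diffeomorphism of $\mathbb R^3$. On $\Omega_s$ it is the deformation of the skeleton, and on $\Omega_f$ it merely parametrises the pores. Let $V,P$ be the Eulerian fluid velocity and pressure composed with $\psi$. Put
$$S(F)G=2\operatorname{sym}(GF^{-1})\operatorname{cof}F,\qquad \Sigma_f=\varepsilon^2S(\nabla\psi)\nabla V-P\operatorname{cof}\nabla\psi .$$
Thus $\Sigma_f$ is the Piola transform of the Newtonian stress, with the usual Darcy scaling of the viscosity. The problem is
$$
\begin{aligned}
&\operatorname{div}DW(\nabla\psi)+f_\varepsilon=0&&\text{in }\Omega_s,\\
&\operatorname{div}\Sigma_f=0,\qquad \operatorname{cof}\nabla\psi:\nabla V=0&&\text{in }\Omega_f,\\
&V=\partial_t\psi,\qquad DW(\nabla\psi)n=\Sigma_fn&&\text{on }\Gamma_\varepsilon .
\end{aligned}\tag{1}
$$
A *solution* satisfies $\det\nabla\psi>0$ and
$$\psi-Ax\in H^1_tH^3(\Omega),\qquad V-A'x\in L^2_tH^3(\Omega_f),\qquad P\in L^2_tH^2(\Omega_f).$$
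Then $\psi(t)$ is a global diffeomorphism by Hadamard's theorem. We identify solutions that have the same skeleton motion and the same Eulerian fields up to a time-dependent translation.

### The Biot system

The unknowns are a deformation $\varphi(t,x)$ with $\varphi-Ax$ periodic, a periodic pressure $p(t,x)$, and a periodic cell displacement $\chi(t,x,y)$. Put $F_0=\nabla\varphi+\nabla_y\chi$. We require $\det F_0>0$ on all of $Y$, so that the pores stay open, and
$$\operatorname{div}_yDW(F_0)=0\ \text{ in }Y_s,\qquad (DW(F_0)+p\operatorname{cof}F_0)n=0\ \text{ on }\Gamma. \tag{2}$$
For $\xi\in\mathbb R^3$, let $(w_\xi,\pi_\xi)$ solve the Stokes problem in the deformed pore:
$$-\operatorname{div}_y(S(F_0)\nabla_yw_\xi)+\operatorname{cof}F_0\,(\nabla_y\pi_\xi-\xi)=0,\qquad \operatorname{cof}F_0:\nabla_yw_\xi=0\quad\text{in }Y_f,$$
with $w_\xi|_\Gamma=0$ and $\int_{Y_f}\pi_\xi=0$. The total stress, pore volume and permeability are
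$$\Pi=\int_{Y_s}DW(F_0)-p\int_{Y_f}\operatorname{cof}F_0,\qquad m=\int_{Y_f}\det F_0,\qquad K\xi=\int_{Y_f}(\operatorname{cof}F_0)^Tw_\xi .$$
We have $K\xi\cdot\xi'=\int_{Y_f}S(F_0)\nabla_y w_\xi:\nabla_y w_{\xi'}$. Moreover, $w_\xi=0$ forces $\nabla_y\pi_\xi=\xi$ on the connected set $O_f$, and hence $\xi=0$. So $K$ is symmetric and positive definite. The Biot system consists of (2) and
$$\operatorname{div}\Pi+|Y_s|f=0,\qquad \partial_tm-\operatorname{div}(K\nabla p)=0. \tag{3}$$
Set $(w_0,\pi_0)=-(w_\xi,\pi_\xi)|_{\xi=\nabla p}$.

### Stability

Define
$$\mathbb A=D^2W(F_0)+p\,D^2\!\det(F_0),\qquad \mathbb B_0=1_{Y_s}D^2W(F_0)-1_{Y_f}\,p\,D^2\!\det(F_0),$$
and $\mathfrak B(H,H')=\int_Y\mathbb B_0H:H'\,dy$. The determinant is a null Lagrangian. Hence, for $H=\Xi+\nabla_y\theta$ with $\Xi$ constant and $\theta\in H^1(Y)$,
$$\mathfrak B(H,H)=\int_{Y_s}\mathbb AH:H-p\,D^2\!\det(\nabla\varphi)\Xi:\Xi. \tag{4}$$
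Let $\mathbb A^h\Xi:\Xi$ be the infimum of (4) over $\theta$. A smooth solution of (2)–(3) on $[0,T]$ is **stable** if there is $c_0>0$ such that:

* **(S1)** $\int_{O_s}\mathbb A(t,x,y)\nabla\theta:\nabla\theta\,dy\ge c_0\int_{O_s}|\nabla\theta|^2dy$ for all $t,x$ and all $\theta\in C_c^\infty(\mathbb R^3)^3$.
* **(S2)** $\int_\Omega\mathbb A^h(t,x)\nabla\theta:\nabla\theta\,dx\ge c_0\int_\Omega|\nabla\theta|^2dx$ for all $t$ and all $\theta\in H^1(\Omega)^3$.

These conditions exclude buckling at the pore scale and at the macroscopic scale. Neither involves $\varepsilon$. Applying (S1) to $\theta(y)\zeta(y/R)$, with $\theta$ periodic, $\zeta$ a cutoff and $R\to\infty$, shows that $\mathbb A$ is coercive on $H^1(Y_s)/\mathbb R^3$. In particular, $\mathbb A^h$ is a well-defined symmetric tensor.

A *homogeneous equilibrium* is a solution $(\bar Ax,\bar p,\bar\chi(y))$ with $\bar A,\bar p$ constant and $f=0$. A solution *starts from rest* if it extends smoothly, together with its loads, by a homogeneous equilibrium for $t\le0$.

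### Results

Given profiles $U_k=(\varphi_k,p_k,\chi_k,w_k,\pi_k)$ with $U_0=(\varphi,p,\chi,w_0,\pi_0)$, put
$$\psi^N=\sum_{k=0}^N\varepsilon^k(\varphi_k+\varepsilon\chi_k^\varepsilon),\quad P^N=\sum_{k=0}^N\varepsilon^k(p_k+\varepsilon\pi_k^\varepsilon),\quad w^N=\sum_{k=0}^N\varepsilon^kw_k^\varepsilon,\quad V^N=\partial_t\psi^N+w^N.$$

**Theorem 1.** *Let $(\varphi,p,\chi)$ be a smooth stable solution of (2)–(3) on $[0,T]$. There are smooth profiles $U_k$ and integers $M_0,N_0$ with the following property. Let $N\ge N_0$, let $\varepsilon$ be small depending on $N$, and let $\|h\|_{H^{5/2}(\Gamma_\varepsilon)}\le\varepsilon^N$.*

*Then (1) has a solution on all of $[0,T]$ with $\psi(0)=\psi^N(0)+h$ on $\Gamma_\varepsilon$. It is the only solution with its initial deformation $\psi(0)|_{\Omega_s}$. After a translation,*
$$\|\psi-\psi^N\|_{H^1_tH^3}+\|V-V^N\|_{L^2_tH^3}+\|P-P^N\|_{L^2_tH^2}\le C_N\varepsilon^{N-M_0}, \tag{5}$$
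*and*
$$\|\psi-\varphi\|_{L^\infty_{t,x}}+\|\nabla\psi-F_0^\varepsilon\|_{L^\infty_{t,x}}+\|V-\partial_t\varphi-w_0^\varepsilon\|_{L^2_tL^\infty_x}+\|P-p\|_{L^2_tL^\infty_x}\le C_N\varepsilon. \tag{6}$$
*If the Biot solution starts from rest, then the solution with initial deformation $\bar Ax+\varepsilon\bar\chi(x/\varepsilon)$ has these properties for every $N\ge N_0$.*

Since $\psi-\varphi=\varepsilon(\varphi_1+\chi^\varepsilon)+O(\varepsilon^2)$, the rate in (6) is sharp whenever $\nabla_y\chi\not\equiv0$ on $Y_s$.

**Theorem 2.** *(a) Suppose that $DW(I)=0$ and $D^2W(I)H:H\ge c|\operatorname{sym}H|^2$ with $c>0$. Then the undeformed state $(x,0,0)$ is a stable homogeneous equilibrium.*

*(b) For every stable homogeneous equilibrium there is $\delta>0$ with the following property. Let $(A-\bar A,f)$ be smooth and vanish for $t\le0$. Then (2)–(3) has a smooth stable solution starting from rest on some interval $[0,T]$. If*
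$$\|A-\bar A\|_{H^1(\mathbb R)}+\|f\|_{H^1(\mathbb R;H^3)}\le\delta,$$
*then $T$ can be taken arbitrarily large.*

For the usual hyperelastic materials, the two theorems thus give convergence from the undeformed state under assumptions on the data alone.

Besides two-scale compactness [2] and the calculus of pseudodifferential operators on a torus [18], we use two standard results.

* **(F1)** On a bounded connected finite union of Lipschitz domains, Poincaré's inequality holds, and $\operatorname{div}$ has a bounded right inverse from mean-zero $L^2$ to $H^1_0$ [11, Ch. III].
* **(F2)** Strongly elliptic systems with smooth coefficients, and the Stokes system, satisfy the local interior and Dirichlet boundary $H^k$ regularity estimates on smooth domains [1], [11, Ch. IV].

## 3. The expansion to all orders

In this section $U=(\varphi,p,\chi,w,\pi)$ denotes an arbitrary smooth profile, with $\varphi,p$ independent of $y$ and $w|_\Gamma=0$. Put $\nabla_\varepsilon=\nabla_y+\varepsilon\nabla_x$, define $\operatorname{div}_\varepsilon$ likewise, and set
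$$F=\nabla_x\varphi+\nabla_\varepsilon\chi,\qquad G=\varepsilon\partial_tF+\nabla_\varepsilon w,$$
$$\Sigma_s=DW(F),\qquad \Sigma_f=\varepsilon S(F)G-(p+\varepsilon\pi)\operatorname{cof}F.$$
Define the residual $\rho(U,\varepsilon)$ by
$$
\begin{aligned}
\rho_1&=\operatorname{div}_\varepsilon\Sigma_s+\varepsilon f&&\text{in }Y_s,\\
\rho_2&=(\Sigma_f-\Sigma_s)n&&\text{on }\Gamma,\\
\rho_3&=\operatorname{div}_\varepsilon(S(F)G)-\operatorname{cof}F\,(\nabla_xp+\nabla_\varepsilon\pi)&&\text{in }Y_f,\\
\rho_4&=\varepsilon\partial_t\det F+\operatorname{div}_\varepsilon((\operatorname{cof}F)^Tw)&&\text{in }Y_f,\\
\rho_5&=\textstyle\operatorname{div}_x\big(\int_{Y_s}\Sigma_s+\int_{Y_f}\Sigma_f\big)+|Y_s|f,\\
\rho_6&=\textstyle\partial_t\int_{Y_f}\det F+\operatorname{div}_x\int_{Y_f}(\operatorname{cof}F)^Tw .
\end{aligned}
$$
The Piola identity $\operatorname{div}_\varepsilon\operatorname{cof}F=0$ gives $\operatorname{div}_\varepsilon\Sigma_f=\varepsilon\rho_3$ and $\operatorname{cof}F:G=\rho_4$. So the residuals in (1) are $\rho_1/\varepsilon,\rho_2,\rho_3,\rho_4/\varepsilon$ at $y=x/\varepsilon$, apart from $f-f_\varepsilon$. The map $\rho$ is smooth at $\varepsilon=0$, and $\rho(U_0,0)=0$. The divergence theorem gives
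$$\int_{Y_s}\rho_1+\int_\Gamma\rho_2=\varepsilon\Big(\rho_5-\int_{Y_f}\rho_3\Big),\qquad\int_{Y_f}\rho_4=\varepsilon\rho_6,\qquad\int_\Omega\rho_5=0. \tag{7}$$

**Proposition 3.** *There are smooth periodic profiles $U_k$, $k\ge1$, such that $\rho(\sum_{k\le N}\varepsilon^kU_k,\varepsilon)=O(\varepsilon^{N+1})$ with all derivatives, for every $N$. If $U_0$ starts from rest, they can be chosen to vanish for $t\le0$.*

*Proof.* Suppose that the residual of $\sum_{j<k}\varepsilon^jU_j$ is $\varepsilon^kr+O(\varepsilon^{k+1})$, where $k\ge1$. By (7),
$$\int_{Y_s}r_1+\int_\Gamma r_2=0,\qquad\int_{Y_f}r_4=0,\qquad\int_\Omega r_5=0. \tag{8}$$
It suffices to solve $D_U\rho(U_0,0)U_k=-r$. Write $H=\nabla\varphi_k+\nabla_y\chi_k$ and $\mathfrak m(H)=\int_{Y_f}\operatorname{cof}F_0:H$. Below, "known" means smooth and determined linearly by $r$.

*The solid cell.* By (4) and the Piola identity, the first two equations say that
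$$\mathfrak B(H,\nabla\theta)-p_k\mathfrak m(\nabla\theta)=\int_{Y_s}r_1\cdot\theta+\int_\Gamma r_2\cdot\theta\qquad(\theta\in H^1(Y)). \tag{9}$$
Here $\mathfrak m(\nabla\theta)=-\int_\Gamma(\operatorname{cof}F_0)n\cdot\theta$. This is a coercive Neumann problem on $Y_s$, and it is compatible by (8). We normalise its solutions to have mean zero and extend them to $Y$ by the smoothness-preserving operator $E$ of Section 4.

Define $H_\Xi=\Xi+\nabla\theta_\Xi$ and $\theta_*$ by
$$\mathfrak B(H_\Xi,\nabla\theta)=0,\qquad \mathfrak B(\nabla\theta_*,\nabla\theta)=\mathfrak m(\nabla\theta)\qquad\text{for all }\theta.$$
Then $H=H_{\nabla\varphi_k}+p_k\nabla\theta_*+\text{known}$. Put $B:\Xi=\mathfrak m(H_\Xi)$ and $\kappa=\mathfrak B(\nabla\theta_*,\nabla\theta_*)$. The functional $\theta\mapsto\mathfrak m(\nabla\theta)$ is nonzero, so $\kappa>0$.

The variations of stress and pore volume satisfy $\Pi':\Xi=\mathfrak B(H,\Xi)-p_k\mathfrak m(\Xi)$ and $m'=\mathfrak m(H)$. Using (9) with $\theta=\theta_\Xi$, we obtain
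$$\Pi'=\mathbb A^h\nabla\varphi_k-Bp_k+\text{known},\qquad m'=B:\nabla\varphi_k+\kappa p_k+\text{known}. \tag{10}$$

*The fluid cell.* The third and fourth equations form a Dirichlet problem for the Stokes system in the deformed pore, with unknowns $(w_k,\pi_k)$. It is compatible by (8). By linearity, the variation of $\int_{Y_f}(\operatorname{cof}F)^Tw$ is
$$-K\nabla p_k+R(\nabla\varphi_k,p_k)+\text{known},$$
where $R(t,x)$ is a smooth family of linear maps. All cell solutions are smooth in $(t,x,y)$ by elliptic regularity.

*The macroscopic equations.* By (S2), the acoustic tensor $\mathcal A(\xi)$ of $\mathbb A^h$ is positive definite for $\xi\ne0$. By (S2) and (8), the fifth equation has a unique mean-zero solution, and $\nabla\varphi_k=\mathcal Pp_k+\text{known}$. Here $\mathcal P(t)$ is a smooth family of pseudodifferential operators of order zero. Testing the equation gives
$$\int_\Omega q\,B:\mathcal Pq=\int_\Omega\mathbb A^h\mathcal Pq:\mathcal Pq\ge0.$$
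Thus $\mathcal S=\kappa+B:\mathcal P$ is invertible on $L^2$. Its principal symbol is
$$\sigma(\xi)=\kappa+B\xi\cdot\mathcal A(\xi)^{-1}B\xi>0, \tag{11}$$
so $\mathcal S^{-1}$ is also pseudodifferential of order zero.

For $\mu=\mathcal Sp_k$, the sixth equation becomes $\partial_t\mu+\mathcal K(t)\mu=\text{known}$. The scalar operator $\mathcal K$ has order two and principal symbol $K\xi\cdot\xi/\sigma(\xi)>0$. Gårding's inequality in each $H^j$ and Galerkin's method give a unique solution with zero initial value, smooth in $x$. The equation then gives smoothness in $t$.

If $U_0$ starts from rest, work on $[-1,T]$. For $t\le0$ we have $\rho(U_0,\varepsilon)=0$. By induction, $r$ and $U_k$ vanish there. ∎

## 4. Uniform inequalities

Fix $N$, take $\varepsilon$ small, and write $F=\nabla\psi^N$. Constants may depend on $N$ and $T$, but not on $\varepsilon$ or $t$. We have $F=F_0^\varepsilon+O(\varepsilon)$, $P^N=p+O(\varepsilon)$ and
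$$\det F\ge c,\qquad|\nabla P^N|\le C,\qquad|\partial_t^j\nabla^k(F,w^N,P^N)|\le C_{jk}\varepsilon^{-k}. \tag{12}$$
In particular, $\psi^N(t)$ is uniformly bi-Lipschitz from $\Omega$ onto the flat torus $\mathbb R^3/A(t)\mathbb Z^3$.

We write $\|\cdot\|,\|\cdot\|_s,\|\cdot\|_f$ for the $L^2$ norms on $\Omega,\Omega_s,\Omega_f$. Poincaré's inequality on each cell gives
$$\|\theta\|\le C\varepsilon\|\nabla\theta\|\quad\text{if }\theta\in H^1(\Omega)\text{ vanishes on one phase.} \tag{13}$$

For $i=s,f$, choose a bounded connected finite union of Lipschitz domains $\Lambda^i$ with $O_i\cap[-3,3]^3\subset\Lambda^i\subset O_i$. This is possible because $O_i$ is smooth and connected. Fix $0\le\zeta\in C_c^\infty((-1,1)^3)$ with $\sum_{k\in\mathbb Z^3}\zeta(\cdot-k)=1$.

**An extension operator.** Use normal coordinates $(y',r)$ near the interface, valid for $|r|<2r_0<1/4$, with $r>0$ in the fluid. Seeley's reflection [16] extends a function $u$ on $O_s$ by
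$$\mathcal Ru(y',r)=\sum_{j\ge0}\alpha_j\,\beta(2^jr)\,u(y',-2^jr)\qquad(0<r<r_0),$$
and by zero in the rest of $O_f$. Here $\beta\in C_c^\infty(-r_0,r_0)$ equals $1$ near $0$. For suitable $\alpha_j$, the operator $\mathcal R$ is locally bounded in every $H^k$.

Take $\omega\in C_c^\infty(O_s\cap(0,1)^3)$ with integral one, and set
$$\mathcal Mu=\sum_k\zeta(\cdot-k)\int u\,\omega(\cdot-k),\qquad Eu=\mathcal Mu+\mathcal R(u-\mathcal Mu).$$
The operator $E$ reproduces constants and commutes with integer translations. On $[0,1]^3$, $Eu$ depends only on $u|_{\Lambda^s}$. Poincaré's inequality on $\Lambda^s$ therefore shows that the rescaled operator satisfies
$$\|\nabla E_\varepsilon u\|\le C\|\nabla u\|_s. \tag{14}$$
Exchanging the phases gives an operator $E^f_\varepsilon$ with $\|\nabla E^f_\varepsilon v\|\le C\|\nabla v\|_f$.

The next lemma adapts the estimates of [19] to moving walls. Unlike the Korn inequality there, part (a) imposes no boundary condition.

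**Lemma 4.**

*(a) For $v\in H^1(\Omega_f)^3$, $\ \|\nabla v\|_f\le C\|\operatorname{sym}(\nabla vF^{-1})\|_f$.*

*(b) For $q\in L^2(\Omega_f)$ put*
$$[q]=\sup_{0\ne\theta\in H^1_0(\Omega_f)^3}\frac{\int_{\Omega_f}q\operatorname{cof}F:\nabla\theta}{\varepsilon\|\nabla\theta\|}.$$
*There is $\bar q\in C^\infty(\Omega)$ with $\|\nabla\bar q\|+\varepsilon^{-1}\|q-\bar q\|_f\le C[q]$.*

*(c) For $q\in L^2(\Omega_f)$ there is $\theta\in H^1(\Omega)^3$ with $\operatorname{cof}F:\nabla\theta=q$ in $\Omega_f$ and $\|\nabla\theta\|\le C\|q\|_f$.*

*Proof.* Put $\Lambda_k=\varepsilon(\Lambda^f+k)$ and $\zeta_k=\zeta(\cdot/\varepsilon-k)$. The sets $\Lambda_k$ have bounded overlap. If the supports of $\zeta_k$ and $\zeta_l$ meet, then $\Lambda_k\cap\Lambda_l$ contains a ball of radius $c\varepsilon$.

For mean-zero $g\in L^2(\Lambda_k)$, use (F1) to solve $\operatorname{div}\hat\theta=g$ in $H^1_0(\Lambda_k)$, and put $\theta=(\operatorname{cof}F)^{-T}\hat\theta$. The Piola identity, (12) and (13) give
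$$\theta\in H^1_0(\Lambda_k),\qquad\operatorname{cof}F:\nabla\theta=g,\qquad\|\nabla\theta\|\le C\|g\|_{L^2(\Lambda_k)}. \tag{15}$$

(a) Tildes denote transport by $\psi^N$. Let $e=\operatorname{sym}\nabla\tilde v$. By (15), the divergence has uniformly bounded right inverses on the sets $\tilde\Lambda_k$. Test the identity
$$\partial_l(\operatorname{skew}\nabla\tilde v)_{ij}=\partial_je_{il}-\partial_ie_{jl}$$
with a field whose divergence is $(\operatorname{skew}\nabla\tilde v)_{ij}$ minus its mean. Together with Poincaré's inequality, this yields infinitesimal rigid motions $r_k$ such that
$$\varepsilon^{-1}\|\tilde v-r_k\|_{L^2(\tilde\Lambda_k)}+\|\nabla(\tilde v-r_k)\|_{L^2(\tilde\Lambda_k)}\le C\|e\|_{L^2(\tilde\Lambda_k)}.$$
For neighbours $k,l$, the same norms of $r_k-r_l$ on the overlap are at most $C\|e\|_{L^2(\tilde\Lambda_k\cup\tilde\Lambda_l)}$. Since $r_k-r_l$ is affine, this bound also holds on $\operatorname{supp}\tilde\zeta_l$.

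Put $\hat v=\sum_k\tilde\zeta_kr_k$. Locally, $\hat v=r_l+\sum_k\tilde\zeta_k(r_k-r_l)$. Summing over $l$ gives
$$\|\operatorname{sym}\nabla\hat v\|_{L^2(\tilde\Omega)}+\|\nabla(\hat v-\tilde v)\|_{L^2(\tilde\Omega_f)}\le C\|e\|_{L^2(\tilde\Omega_f)}.$$
On a flat torus, $\|\nabla\hat v\|_{L^2}^2\le2\|\operatorname{sym}\nabla\hat v\|_{L^2}^2$. This proves (a).

(b) Let $c_k$ be the mean of $q$ on $\Lambda_k$. Apply (15) to each $q-c_k$, and insert the sum of the resulting fields in the definition of $[q]$. This gives
$$\sum_k\|q-c_k\|_{L^2(\Lambda_k)}^2\le C\varepsilon^2[q]^2.$$
Comparing on the overlaps, the sum of $\varepsilon^3|c_k-c_l|^2$ over neighbours obeys the same bound. Take $\bar q=\sum_kc_k\zeta_k$.

(c) Extend $(q/\det F)\circ(\psi^N)^{-1}$ to the deformed solid by the constant that makes its mean zero. Apply $\nabla\Delta^{-1}$ on the flat torus and pull back. ∎

The proof of (a), with the phases exchanged, $\varepsilon=1$ and the identity map, also gives
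$$\int_{O_s}|\nabla\theta|^2\le C\int_{O_s}|\operatorname{sym}\nabla\theta|^2\qquad(\theta\in C_c^\infty(\mathbb R^3)^3). \tag{16}$$
In that case $\hat v$ has compact support, and one uses Korn's inequality in $\mathbb R^3$.

Now put
$$\mathbb D=D^2\!\det(F),\qquad\mathbb B=1_{\Omega_s}D^2W(F)-1_{\Omega_f}P^N\mathbb D,\qquad Q_t(z)=\int_\Omega\mathbb B\nabla z:\nabla z .$$

**Lemma 5.** *For small $\varepsilon$, $Q_t(z)\ge c\|\nabla z\|^2$ whenever $z\in H^1_0(\Omega_s)^3$ (extended by zero), or $z=E_\varepsilon u$ with $u\in H^1(\Omega_s)^3$.*

*Proof.* For frozen $(t,x)$ and compactly supported $\theta$, the null Lagrangian property gives
$$\int_{\mathbb R^3}\mathbb B_0\nabla\theta:\nabla\theta\,dy=\int_{O_s}\mathbb A\nabla\theta:\nabla\theta\,dy.$$
Take a fine partition of unity $\sum\eta_i^2=1$ on $\Omega$, independent of $\varepsilon$. Freeze the slow variable on each support, and apply the rescaled (S1) to $\eta_iz$. For every $\delta>0$ and $z\in H^1(\Omega)^3$ we obtain
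$$Q_t(z)\ge c_0\|\nabla z\|_s^2-(\delta+C\varepsilon)\|\nabla z\|^2-C_\delta\|z\|^2. \tag{17}$$
With (13), this proves the first case.

Suppose the second case fails. Then there are $\varepsilon_j\to0$, $t_j\to t$ and mean-zero $z_j=E_{\varepsilon_j}u_j$ with $\|\nabla z_j\|=1$ and $\limsup Q_{t_j}(z_j)\le0$. Along a subsequence, $z_j\to z$ in $L^2$, and $\nabla z_j$ converges two-scale to $G=\nabla z+\nabla_yz^1$ with $z^1\in L^2(\Omega;H^1(Y))$. By (14) and (17), $z\neq0$.

For smooth $\theta(x)$ and $\theta^1(x,y)$, put $G'=\nabla\theta+\nabla_y\theta^1$. Apply (17) to $z_j-\theta-\varepsilon_j\theta^1(x,x/\varepsilon_j)$ and expand the quadratic form:
$$\liminf Q_{t_j}(z_j)\ge\int_\Omega\mathfrak B(2G-G',G')-\delta\big(1+\|G'\|_{L^2}\big)^2-C_\delta\|z-\theta\|^2.$$
Let $(\theta,\theta^1)\to(z,z^1)$ and then $\delta\to0$. By (S2),
$$\liminf Q_{t_j}(z_j)\ge\int_\Omega\mathfrak B(G,G)\ge\int_\Omega\mathbb A^h\nabla z:\nabla z>0.$$
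This is a contradiction. ∎

## 5. The linearised problem

We seek a solution of (1) of the form
$$\psi=\psi^N+z,\qquad z=E_\varepsilon u,\qquad V=V^N+v,\qquad P=P^N+q. \tag{18}$$
We extend $v$ to $\Omega_s$ by $\partial_tu$. The no-slip condition then says that $v\in H^1(\Omega)$.

Define $\mathbb TH=(DS(F)[H])(\varepsilon\nabla V^N)$. By (12), the tensors $\mathbb T,\mathbb B,\partial_t\mathbb B$ are uniformly bounded. The linearisation $L(u,v,q)=(\ell,g,h)$ is
$$\int_\Omega\mathbb B\nabla z:\nabla\theta+\int_{\Omega_f}\big(\varepsilon^2S(F)\nabla v+\varepsilon\mathbb T\nabla z-q\operatorname{cof}F\big):\nabla\theta=\ell(\theta)\qquad(\theta\in H^1(\Omega)^3), \tag{19}$$
$$\operatorname{cof}F:\nabla v+\mathbb D\nabla z:\nabla V^N=g\ \text{ in }\Omega_f,\qquad u(0)|_{\Gamma_\varepsilon}=h. \tag{20}$$

We work on $(0,\tau)$ with $\tau\le T$. The $H^1_t$ norm is taken to be the supremum norm plus the $L^2_t$ norm of the time derivative. With this choice, all constants below are uniform in $\tau$. A quantity is *polynomially bounded* if it is at most $C\varepsilon^{-M}$ with $M$ **independent of $N$**.

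Let $\mathcal X_0$ consist of the triples
$$u\in H^1_tH^1(\Omega_s),\qquad v\in L^2_tH^1(\Omega),\qquad q\in L^2_tL^2(\Omega_f),\qquad v=\partial_tu\text{ on }\Omega_s,$$
modulo the translations $(c(t),c'(t),0)$. Norms refer to the representative with $\int_{\Omega_s}u=0$.

Let $\mathcal D_0$ consist of the triples $(\ell,g,h)$ such that:

* $\ell\in L^2_t(H^1(\Omega))'$ vanishes on constants, and its restriction $\ell_s$ to $H^1_0(\Omega_s)$ lies in $H^1_tH^{-1}(\Omega_s)$;
* $g\in L^2_tL^2(\Omega_f)$ and $h\in H^{1/2}(\Gamma_\varepsilon)/\mathbb R^3$.

Dual norms $\|\cdot\|_*$ are taken with respect to $\|\nabla\theta\|$.

**Proposition 6.** *$L:\mathcal X_0\to\mathcal D_0$ is an isomorphism with polynomially bounded inverse.*

*Proof.* **Existence.** Fix $t$ and the trace $\gamma=u|_{\Gamma_\varepsilon}$. By Lemma 5, equation (19) for $\theta\in H^1_0(\Omega_s)$ determines $u$. Once this holds, (19) depends only on $\theta|_{\Omega_f}$ modulo constants.

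Together with the divergence equation in (20), it is then a saddle-point problem for $(v,q)\in H^1(\Omega_f)/\mathbb R^3\times L^2(\Omega_f)$. Since
$$S(F)G:G=2\det F\,|\operatorname{sym}(GF^{-1})|^2,$$
Lemma 4(a) gives coercivity. Lemma 4(c) gives the inf–sup condition. So $(v,q)$ is uniquely determined.

The remaining condition $\partial_t\gamma=v|_{\Gamma_\varepsilon}$ is a linear ODE in $H^{1/2}(\Gamma_\varepsilon)/\mathbb R^3$. Its operator is bounded and continuous in $t$, and its source is in $L^2_t$. Solving it gives a unique solution in $\mathcal X_0$.

For the estimate, put
$$a=\|\nabla u\|_s,\qquad d=\varepsilon\|\nabla v\|_f,\qquad b=\varepsilon^{-1}\big(\|\ell\|_*+\|\partial_t\ell_s\|_*+\|g\|_f\big).$$
By (14) and Lemma 5, both $Q_t(z)$ and $\|\nabla z\|^2$ are comparable to $a^2$.

**Step 1: the solid velocity.** Differentiate (19) in time for $\theta\in H^1_0(\Omega_s)$, and then take $\theta=\partial_tu-E^f_\varepsilon(v|_{\Omega_f})$. Lemma 5 gives
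$$\|\nabla\partial_tu\|_s\le C(\|\nabla v\|_f+a+\|\partial_t\ell_s\|_*).$$
The relative velocity $w=v-\partial_tz$ lies in $H^1_0(\Omega_f)$. By (13) and (14),
$$\varepsilon\|\nabla\partial_tz\|+\varepsilon\|\nabla v\|+\|w\|\le C(a+b+d). \tag{21}$$

**Step 2: the pressure.** Linearising the Piola identity gives $\operatorname{div}(\mathbb D\nabla z)=0$. By density, this holds for all $z\in H^1$. Hence, for smooth scalar $\eta$ and $\theta\in H^1_0(\Omega_f)^3$,
$$\int_{\Omega_f}\eta\,\mathbb D\nabla z:\nabla\theta=-\int_{\Omega_f}(\mathbb D\nabla z)\nabla\eta\cdot\theta. \tag{22}$$
Taking $\eta=P^N$ and using $|\nabla P^N|\le C$, we get
$$\Big|\int_\Omega\mathbb B\nabla z:\nabla\theta\Big|\le Ca\|\theta\|\qquad(\theta\in H^1_0(\Omega_f)^3). \tag{23}$$
Use such $\theta$ in (19), together with (13), to bound $[q]$. Then use the field from Lemma 4(c) in (19) to bound $\|q\|_f$. The result is
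$$[q]+\|q\|_f\le C(a+b+d). \tag{24}$$

**Step 3: the work of the pressure.** Since $\nabla V^N=\partial_tF+\nabla w^N$, equation (20) gives
$$\int_{\Omega_f}q\operatorname{cof}F:\nabla v=\int_{\Omega_f}q\,(g-\mathbb D\nabla z:\partial_tF)-\int_{\Omega_f}q\,\mathbb D\nabla z:\nabla w^N.$$
The first integral on the right is bounded by $C\|q\|_f(a+b)$. In the second, $\nabla w^N$ has size $1/\varepsilon$. Split $q=\bar q+(q-\bar q)$ as in Lemma 4(b), and apply (22) with $\eta=\bar q$ and $\theta=w^N$:
$$\Big|\int_{\Omega_f}q\,\mathbb D\nabla z:\nabla w^N\Big|\le Ca\big(\|\nabla\bar q\|+\varepsilon^{-1}\|q-\bar q\|_f\big)\le Ca[q].$$
By (24),
$$\Big|\int_{\Omega_f}q\operatorname{cof}F:\nabla v\Big|\le C(a+b)(a+b+d). \tag{25}$$

**Step 4: the energy.** Test (19) with $v=\partial_tz+w$. Since $\mathbb B$ is symmetric,
$$\int_\Omega\mathbb B\nabla z:\nabla\partial_tz=\tfrac12\tfrac{d}{dt}Q_t(z)+O(a^2).$$
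The viscous term is at least $cd^2$ by Lemma 4(a). The term containing $\mathbb T$ is $O(ad)$. By (21) and (23),
$$\Big|\int_\Omega\mathbb B\nabla z:\nabla w\Big|+|\ell(v)|\le C(a+b)(a+b+d).$$
Combining these bounds with (25) and Young's inequality gives
$$\frac{d}{dt}Q_t(z)+c\,d^2\le C\,Q_t(z)+C\,b^2, \tag{26}$$
with constants independent of $\varepsilon$.

The Dirichlet problem in the solid at $t=0$ bounds $a(0)$ polynomially in terms of $h$ and $\ell_s(0)$. Gronwall's lemma, (21) and (24) finish the proof. ∎

To handle the nonlinearity we need two more derivatives. Let $\mathcal X\subset\mathcal X_0$ be the space of triples with
$$u\in H^1_tH^3(\Omega_s),\qquad v|_{\Omega_f}\in L^2_tH^3(\Omega_f),\qquad q\in L^2_tH^2(\Omega_f).$$
Let $\mathcal D\subset\mathcal D_0$ be the space of data with $g\in L^2_tH^2$, $h\in H^{5/2}/\mathbb R^3$ and
$$\ell(\theta)=\int_{\Omega_s}r_s\cdot\theta+\int_{\Omega_f}r_f\cdot\theta+\int_{\Gamma_\varepsilon}r_\Gamma\cdot\theta,$$
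where $r_s\in H^1_tH^1$, $r_f\in L^2_tH^1$ and $r_\Gamma\in L^2_tH^{3/2}$. Both spaces carry their natural norms.

The constants in the trace, Sobolev, product and elliptic estimates used below are polynomially bounded. Indeed, after the rescaling $x=\varepsilon y$, the geometry is fixed and the coefficients have bounded derivatives by (12). One applies the local estimates and sums over cells. The resulting powers of $\varepsilon$ do not depend on $N$.

**Proposition 7.** *$L:\mathcal X\to\mathcal D$ is an isomorphism with polynomially bounded inverse.*

*Proof.* Integration by parts shows that $L$ maps $\mathcal X$ boundedly into $\mathcal D$. Let $\mathbf d\in\mathcal D$ and $X=(u,v,q)=L^{-1}\mathbf d\in\mathcal X_0$.

Take a smooth tangent field $Z$ on $\Gamma$. Extend it in normal coordinates, independently of $r$ for $|r|\le r_0$, and cut it off further out. Let $\Theta_\lambda$ be the flow of $\varepsilon Z(x/\varepsilon)$. It preserves both phases and does not depend on $t$. Composition with $\Theta_\lambda$ therefore defines a group $\Theta_\lambda^*$ on $\mathcal X_0$. It also defines a group on $\mathcal D_0$, where $(\Theta_\lambda^*\ell)(\theta)=\ell(\theta\circ\Theta_{-\lambda})$.

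We claim that $L_\lambda=\Theta_\lambda^*L\Theta_{-\lambda}^*$ is $C^2$ in $\lambda$ in the operator norm from $\mathcal X_0$ to $\mathcal D_0$. After a change of variables, $L_\lambda$ is given by (19)–(20) with two modifications.

First, the coefficients are composed with $\Theta_\lambda$ and multiplied by Jacobian factors. On each phase they depend smoothly on $(\lambda,t,x)$.

Second, $E_\varepsilon$ is replaced by $\Theta_\lambda^*E_\varepsilon\Theta_{-\lambda}^*$. The rescaled reflection $\mathcal R_\varepsilon$ commutes with the flow. The difference $E_\varepsilon-\mathcal R_\varepsilon$ has the form $u\mapsto\sum_ke_k\int u\,\omega_k$, where $e_k,\omega_k$ are rescaled translates of fixed smooth compactly supported functions. Its conjugate is therefore smooth in $\lambda$ in operator norm.

This proves the claim, with polynomial bounds on the derivatives at $\lambda=0$.

The regularity of $\mathbf d$ makes $\lambda\mapsto\Theta_\lambda^*\mathbf d$ a $C^2$ curve in $\mathcal D_0$. For the three terms of $\ell$, one derivative is placed on the density and one on $\theta$. Hence
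$$\Theta_\lambda^*X=L_\lambda^{-1}\Theta_\lambda^*\mathbf d$$
is $C^2$ in $\mathcal X_0$. By Proposition 6, its first two derivatives at $0$ are polynomially bounded multiples of $\|\mathbf d\|_{\mathcal D}$.

Let $\gamma=u|_{\Gamma_\varepsilon}$. Then $\gamma\circ\Theta_\lambda$ is $C^2$ in $H^1_t(H^{1/2}/\mathbb R^3)$. Its mean over $\Gamma_\varepsilon$ is smooth in $\lambda$, by a change of variables. Thus $Z^2\gamma\in H^1_tH^{1/2}$, where $Z$ now denotes differentiation along the rescaled field.

Choose finitely many fields $Z_j$ that span every tangent plane. The operator $\sum_jZ_j^2$ is elliptic on $\Gamma_\varepsilon$, so $\gamma\in H^1_tH^{5/2}$.

By (S1), $D^2W(F)$ is uniformly strongly elliptic on the solid, because the quadratic form $D^2\!\det$ vanishes on rank-one matrices. Apply (F2) to
$$-\operatorname{div}(D^2W(F)\nabla u)=r_s,\qquad u|_{\Gamma_\varepsilon}=\gamma,$$
and to its time derivative. This gives $u\in H^1_tH^3(\Omega_s)$, and hence $z\in H^1_tH^3(\Omega)$.

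Finally, after transport by $\psi^N$, the pair $(v,q)$ solves a Stokes system in the pores. Its force is in $L^2_tH^1$, its divergence is in $L^2_tH^2$, and its boundary value $\partial_t\gamma$ is in $L^2_tH^{5/2}$. By (F2), $X\in\mathcal X$. Each step has a polynomially bounded constant. ∎

## 6. Proof of Theorem 1

Insert (18) into (1). Let $\mathcal G(X)$ be the triple consisting of the functional
$$\theta\mapsto\int_{\Omega_s}\big(DW(\nabla\psi):\nabla\theta-f_\varepsilon\cdot\theta\big)+\int_{\Omega_f}\Sigma_f:\nabla\theta,$$
the function $\operatorname{cof}\nabla\psi:\nabla V$, and $u(0)|_{\Gamma_\varepsilon}-h$. The functional vanishes on constants because $\int_{\Omega_s}f_\varepsilon=0$. Zeros of $\mathcal G$ are solutions of (1) with the required initial interface, up to translation.

In three dimensions, $H^1_tH^2$ is a Banach algebra. It embeds in $L^\infty$, is stable under smooth composition, and acts on $L^2_tH^2$ by multiplication. The solid stress depends only on $\nabla z\in H^1_tH^2$. The fluid terms are smooth in $\nabla z$ and affine in $(\nabla v,q)\in L^2_tH^2$. So $\mathcal G$ is a smooth map from a neighbourhood of $0$ in $\mathcal X$ to $\mathcal D$, and $D\mathcal G(0)=L$.

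By Propositions 3 and 7, there is $M$, independent of $N$, such that
$$\|L^{-1}\|\le C\varepsilon^{-M},\qquad\sup_{\|X\|_{\mathcal X}\le\varepsilon^M}\|D^2\mathcal G(X)\|\le C\varepsilon^{-M},\qquad\|\mathcal G(0)\|_{\mathcal D}\le C\varepsilon^{N-M}.$$
We take $M$ so large that $\|\nabla z\|_{L^\infty}\le C\varepsilon$ on this ball. In particular, $\det\nabla\psi>0$ there.

On the ball of radius $\varepsilon^{2M+1}$, the map $X\mapsto X-L^{-1}\mathcal G(X)$ has Lipschitz constant at most $C\varepsilon$. If $N\ge4M+2$ and $\varepsilon$ is small, it maps the ball into itself. Hence $\mathcal G$ has exactly one zero $X$ in the ball, and
$$\|X\|_{\mathcal X}\le C\varepsilon^{N-2M}<\varepsilon^{2M+1}. \tag{27}$$
This holds on every interval $(0,\tau)$ with $\tau\le T$. Taking $\tau=T$ proves existence and (5). For $N_0$ large enough, (6) follows by Sobolev embedding.

*Uniqueness.* Let a second solution, with deformation $\hat\psi$, have the same initial value on $\Omega_s$. Let $[0,\tau_0]$ be the maximal interval on which the two solutions agree, and suppose that $\tau_0<T$.

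The function $\hat u=(\hat\psi-\psi^N)|_{\Omega_s}$ is continuous in $H^3$. So $\psi^N+E_\varepsilon\hat u$ is a diffeomorphism up to some time $\tau>\tau_0$. It agrees with $\hat\psi$ on the solid, and therefore parametrises the same pore space. Pull back the Eulerian fields of the second solution by this map. Since $H^3$ diffeomorphisms preserve $H^3$ and $H^2$, we obtain a zero $\hat X\in\mathcal X$ of $\mathcal G$ on $(0,\tau)$.

As $\tau\downarrow\tau_0$, the norm of $\hat X-X$ on $(0,\tau)$ tends to zero. By (27), $\hat X$ lies in the uniqueness ball for $\tau$ close to $\tau_0$. Then $\hat X=X$ on $(0,\tau)$, which contradicts maximality.

*Starting from rest.* Apply the construction on $[-1,T]$ with $h=0$. On $[-1,0]$, Proposition 3 gives $\psi^N=\bar Ax+\varepsilon\bar\chi(x/\varepsilon)$ and $\mathcal G(0)=0$. So $X=0$ there. The deformation at $t=0$ is therefore the stated one, and by uniqueness the solution does not depend on $N$. ∎

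## 7. Proof of Theorem 2

(a) Condition (S1) follows from (16). Next,
$$\mathbb A^h\Xi:\Xi\ge c\min_\theta\int_{Y_s}|\operatorname{sym}(\Xi+\nabla\theta)|^2.$$
The minimum is a quadratic form in $\operatorname{sym}\Xi$. If it vanishes, then $\Xi y+\theta$ is an infinitesimal rigid motion on the connected set $O_s$. Periodicity of $\theta$ then forces $\operatorname{sym}\Xi=0$. Hence $\mathbb A^h\Xi:\Xi\ge c'|\operatorname{sym}\Xi|^2$, and Korn's inequality on the torus gives (S2).

(b) *The constitutive laws.* Regard (2), with parameters $(\Xi,p)$ in place of $(\nabla\varphi,p)$, as an equation for $\chi\in H^3(Y_s)/\mathbb R^3$. By the Piola identity, its residual is a compatible Neumann datum in $H^1(Y_s)\times H^{3/2}(\Gamma)$. By (S1), its linearisation at the equilibrium is an isomorphism onto such data.

The implicit function theorem and elliptic regularity give a solution $\chi(\Xi,p;y)$, smooth in all variables, for $(\Xi,p)$ near $(\bar A,\bar p)$. Extend it to $Y$ as $\bar\chi+E(\chi-\bar\chi)$. Then $\Pi,m,K$ are smooth functions of $(\Xi,p)$, and the derivatives of $\Pi,m$ are given by (10) without the known terms. The conditions $\det F_0>0$, (S1) and (S2) persist when $(\nabla\varphi,p)$ is uniformly close to $(\bar A,\bar p)$.

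*The evolution.* Let
$$\mathbb E=H^1(\mathbb R;H^2(\Omega))\cap L^2(\mathbb R;H^4(\Omega))\subset C_0(\mathbb R;H^3(\Omega)).$$
By the usual product and composition estimates, smooth functions vanishing at $0$ act smoothly on a neighbourhood of $0$ in $\mathbb E$. Write $\varphi=A(t)x+u$, and take $\nabla u\in\mathbb E$ and $p-\bar p\in\mathbb E$ as unknowns. System (3) holds if the following three quantities vanish:

* $\nabla\Delta^{-1}(\operatorname{div}\Pi+|Y_s|f)$, which is a gradient in $\mathbb E$;
* the spatially mean-free part of $\partial_tm-\operatorname{div}(K\nabla p)$, which lies in $L^2(\mathbb R;H^2)$;
* $\int_\Omega m\,dx-m(\bar A,\bar p)$, which lies in $H^1(\mathbb R)$.

They depend smoothly on the unknowns and on $(A-\bar A,f)\in H^1(\mathbb R)\times H^1(\mathbb R;H^3)$.

The linearisation at the equilibrium has constant coefficients. For a spatial frequency $\xi\in2\pi\mathbb Z^3\setminus\{0\}$, eliminating $\hat u$ gives
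$$\sigma(\xi)\,\partial_t\hat p+(K\xi\cdot\xi)\,\hat p=\text{datum}.$$
Here $\sigma$ is given by (11), and is bounded above and below by positive constants. For $\xi=0$ the equation is $\kappa\hat p=\text{datum}$. By the Fourier transform in time, the linearisation is an isomorphism between the stated spaces. By Duhamel's formula, its inverse preserves support in $\{t\ge0\}$.

For small loads, the implicit function theorem now gives a unique small solution, which depends smoothly on the loads. Applying the theorem in the closed subspaces of functions supported in $\{t\ge0\}$ shows that this solution equals the equilibrium for $t\le0$.

By uniqueness, the solution map commutes with translations in $(t,x)$. If $(A-\bar A,f)$ is smooth and compactly supported in time, its translates depend smoothly on the shift. The same then holds for the solution, which is therefore smooth. It is stable because it is uniformly close to the equilibrium.

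Finally, given $T$, cut off $(A-\bar A,f)$ on $[T,T+1]$. This increases its norm by at most a factor independent of $T$, which proves the claim for small loads. For arbitrary loads, multiply $(A-\bar A,f)$ by $\eta(t/T)$, where $\eta\in C_c^\infty(\mathbb R)$ equals $1$ on $[0,1]$. Since $(A-\bar A,f)$ vanishes at $t=0$, the norm of the product tends to zero as $T\to0$. This gives a solution on a short interval. ∎
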